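\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IL}{\mathbb{L}}
\newcommand{\IV}{\mathbb{V}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Some explicit Fuchsian groups with modular embeddings]
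{Some explicit Fuchsian groups\\ with modular embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20H10, 34M50, 11F06, 14D07}
\keywords{Modular embeddings, non-arithmetic Fuchsian groups, Heun equations,
Okamoto transformations, triangle groups, Belyi maps}

\begin{abstract}
Infinitely many commensurability classes of cocompact Fuchsian groups,
containing no arithmetic group and no triangle group, will be shown to admit
modular embeddings. A non-arithmetic example with cusps, whose trace field is
not Galois over $\IQ$, will also be given.
\end{abstract}

\maketitle

\section{Introduction}

Every compact hyperbolic orbifold surface has a Fuchsian group and a
uniformising differential equation, but one can very seldom write down both.
It is rarer still for the solutions of the equation to be periods of algebraic
varieties. When this happens the group has a \emph{modular embedding}: even if
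it is not arithmetic, its quotient sits (up to a finite cover) as a Kobayashi
geodesic curve in a Shimura variety. Our subject is the question of how many
such groups there are.

Arithmetic groups have modular embeddings for trivial reasons, and Cohen and
Wolfart \cite{CW} constructed them for all triangle groups. Schmutz Schaller
and Wolfart \cite{SW} asked whether there are any other examples. If cusps are
allowed there are infinitely many: the Teichm\"uller curves of Calta and
McMullen \cite{Calta,McM03} give examples, as do all Teichm\"uller curves
\cite{Moller} (see the survey \cite{McM23}). But a Teichm\"uller curve is never
compact.

The first further cocompact examples were found recently by Stover
\cite{Stover}, among the totally geodesic curves on non-arithmetic ball
quotients. Only finitely many commensurability classes of such ball quotients
are known, and each quotient contains only finitely many geodesic curves
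\cite{BFMS,BU}. This left open whether the cocompact examples are just the
arithmetic groups, the triangle groups and a finite list of exceptions. We will
show that they are not.

\begin{thm}\label{thm: main}
Let $u,v$ be positive rational numbers such that
\begin{equation}\label{eq: angles}
3u+v=\frac1{m_1},\quad 3v-u=\frac1{m_2},\quad
3u-v=\frac1{m_3},\quad u+3v=\frac1{m_4}
\end{equation}
for integers $m_i\ge2$. Let $\Ga(u,v)$ be the cocompact Fuchsian group
uniformising $\IP^1$ with cone points of orders $m_1,m_2,m_3,m_4$ at
$0,1/9,1,\infty$. Then $\Ga(u,v)$ has a modular embedding.

The groups $\Ga_k=\Ga(\frac{2}{35k},\frac1{35k})$, of signature
$(5k,35k,7k,7k)$, are non-arithmetic for all $k\ge1$. For $k\ge16$ they are
pairwise incommensurable, and none of them is commensurable with a triangle
group.
\end{thm}

The groups are as explicit as the orbifolds. Each is the rotation subgroup of
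the reflection group of a hyperbolic quadrilateral, whose shape is given in
Proposition \ref{prop: shape}.

All the non-arithmetic examples mentioned so far have trace fields which are
abelian over $\IQ$. The following appears to be the first for which this
fails.

\begin{thm}\label{thm: cubic}
There is a non-arithmetic lattice of signature $(2,\infty,\infty,\infty)$ with
a modular embedding, whose invariant trace field is the non-Galois cubic field
$\IQ[x]/(x^3-4x-2)$.
\end{thm}

The method comes from section 5 of Boalch's article \cite{Boalch} on algebraic
solutions of the sixth Painlev\'e equation. There one pulls back a
hypergeometric equation along a rational map, reading off the monodromy from
the topology of the map, and one uses Okamoto transformations to change the
monodromy group while keeping some of its traces. In \cite{Boalch} this turns
the octahedral group into the $(2,3,8)$ triangle group. Here the same two
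operations will be used to get away from triangle groups altogether.

Theorem \ref{thm: main} also bears on the arithmetic of differential
equations. D. and G. Chudnovsky \cite{CC} expected uniformising equations of
geometric origin to occur only for arithmetic groups and for groups
commensurable with triangle groups. Counterexamples with cusps were given by
Bouw and M\"oller \cite{BM}. The operators \eqref{eq: main op} below give an
infinite family of compact ones.

\section{From modular embeddings to Heun}\label{sn: strategy}

Let $\Ga\subset\PSL_2(\IR)$ be a lattice, acting on the upper half-plane
$\IH$. Its invariant trace field is
$K=\IQ(\tr(\ga)^2:\ga\in\Ga)$. This depends only on the commensurability class
of $\Ga$ (commensurability will always be understood up to conjugation).
Applying $\si\in\Aut(\IC)$ to matrix entries gives a homomorphism
$\ga\mapsto\ga^\si$ from $\Ga$ to $\PSL_2(\IC)$.

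\begin{defn}
The lattice $\Ga$ has a modular embedding if its traces are algebraic integers
and, for every $\si\in\Aut(\IC)$, either

$\bullet$ $\Ga^\si$ is conjugate to a subgroup of $\PSU_2$, or

$\bullet$ $\Ga^\si$ preserves a round disc $D_\si\subset\IP^1$, and there is a
holomorphic map $\phi_\si:\IH\to D_\si$ with
$\phi_\si\circ\ga=\ga^\si\circ\phi_\si$ for all $\ga\in\Ga$.
\end{defn}

In this case $K$ is a totally real number field, and a subgroup of finite
index in $\Ga$ lies in an arithmetic group acting on a product of discs, one
for each embedding of $K$ of the second kind. The $\phi_\si$ are the components
of an equivariant embedding of $\IH$ in this product. Thus, up to finite index,
this is the notion of \cite{CW,SW,Stover}.

We will recognise such groups from their differential equations. Call a
holomorphic function on a small disc a \emph{period} if it has the form
$y(z)=\int_{c_z}\omega$. Here $S\to\IC$ is a smooth morphism of
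quasi-projective varieties with fibres $S_z$ of dimension $r$, $\omega$ is a
regular relative $r$-form, and $c_z$ is a continuous family of $r$-cycles in
the fibres. The next statement is a form of a known principle (compare
\cite{Simpson,Moller,Stover}). We include a proof of the version needed.

\begin{prop}\label{prop: criterion}
Let $L$ be a second order Fuchsian operator on $\IP^1$ whose only singular
points are $a_1,\ldots,a_n$. Suppose the exponent difference at $a_i$ is
$1/m_i$, for integers $m_i\ge2$ with $\sum(1-1/m_i)>2$. Let $\Ga$ be the
Fuchsian group uniformising $\IP^1$ with a cone point of order $m_i$ at each
$a_i$. If some nonzero solution of $L$ is a period, then the projective
monodromy of $L$ is conjugate to the inclusion $\Ga\subset\PSL_2(\IR)$, and
$\Ga$ has a modular embedding.
\end{prop}

\begin{proof}
First, the local system $\IL$ of solutions is irreducible. Otherwise some
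solution would have a rational logarithmic derivative. The residue theorem
would then give $\sum e_i\le0$ for some choice of an exponent $e_i$ at each
$a_i$. But by Fuchs' relation
$\sum e_i=\frac12(n-2+\sum\pm1/m_i)>0$.

By the assumption on the exponents, the ratio of two independent solutions
lifts to a locally injective holomorphic map $\psi:\IH\to\IP^1$. It is
equivariant for the projective monodromy $\rho:\Ga\to\PSL_2(\IC)$.

Now we use two theorems of Deligne.

\noindent 1) Over some Zariski dense open set $U\subset\IC$ the groups
$H_r(S_z,\IC)$ form a local system, and each of its irreducible subquotients is
a direct summand of $\IV\otimes\IC$ for some polarisable integral variation of
Hodge structure $\IV$ on $U$. (This is the weight spectral sequence of a
relative normal crossings compactification, together with semisimplicity; see
\cite{Del71}, 3.2 and 4.2.)

\noindent 2) Every irreducible summand of such a $\IV\otimes\IC$ underlies a
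polarised complex variation of Hodge structure (\cite{Del87}, 1.13).

We may assume $U$ contains no $a_i$. Integration of $\omega$ maps the local
system generated by $c_z$ onto a nonzero subsystem of $\IL$, and so onto $\IL$.
By 1), $\IL$ is a summand of some $\IV\otimes\IC$, and then so is $\IL^\si$ for
every $\si$. In particular the monodromy eigenvalues of $\IL$ are algebraic
units, so the traces of $\rho$ are algebraic integers.

Apply 2) to $\IL^\si$. If only one Hodge type occurs then $\rho^\si$ is
unitary. Otherwise two types occur, and they are adjacent by Griffiths
transversality and irreducibility. The polarisation then has signature
$(1,1)$, and the Hodge line defines a nonconstant equivariant holomorphic map
from the universal cover of $U$ to a round disc. Since the projective monodromy
factors through $\Ga$, this map descends to the complement of a discrete subset
of $\IH$. As it takes values in a disc, it extends to a
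$\rho^\si$-equivariant map $\phi_\si$ on $\IH$.

It remains to identify $\rho$. Choose a torsion-free subgroup of finite index
in $\Ga$, with compact quotient $X$ of genus $g\ge2$. If $\rho$ were unitary,
$\psi$ would pull back the round metric to a positively curved metric on $X$,
which is impossible. So we have the map $\phi=\phi_{\rm id}$. The
Gauss--Bonnet formula, applied to the pullback of the hyperbolic metric, shows
that $\phi$ has fewer than $2g-2$ critical points on $X$, counted with
multiplicity. If $\phi\ne\psi$ then the M\"obius invariant expression
$$\frac{d\phi\,d\psi}{(\phi-\psi)^2}$$
is a nonzero meromorphic quadratic differential on $X$. Its order at each point
is at most that of $d\phi$, whereas its degree is $4g-4$. This is a
contradiction, so $\phi=\psi$.

Thus $\psi$ pulls back the hyperbolic metric to a smooth conformal metric of
curvature $-1$ on $X$, which must be the Poincar\'e metric. Hence $\psi$ is a
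M\"obius transformation and $\rho(\ga)=\psi\ga\psi^{-1}$.
\end{proof}

So we need equations which are solved by periods and have no apparent
singularities. With three singular points we only get triangle groups, so we
take four. The positions we will need are $0,1/9,1,\infty$. Writing
$\vt=z\,d/dz$, the general Heun operator with these singular points is
\begin{equation}\label{eq: heun}
H(a,b,c)=\vt(\vt+c-1)-zB(\vt)+9z^2(\vt+a)(\vt+b),
\end{equation}
where $B(\vt)=10\vt^2+B_1\vt+B_0$. Its exponents are listed in appendix
\ref{apx: exponents}.

Pulling back hypergeometric equations gives Heun equations solved by periods.
This alone is of no use, since the monodromy stays inside that of the
hypergeometric equation. The way out is to exchange $b$ and $c$, keeping $B$
fixed.

\begin{lem}\label{lem: swap}
Suppose $\sum_{n\in\nu+\IZ}f_nz^n$ is a formal solution of $H(a,b,c)$, and that
the numbers $g_n$ satisfy $(n+b)g_{n+1}=(n+c)g_n$. Then $\sum g_nf_nz^n$ is a
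formal solution of $H(a,c,b)$.
\end{lem}

\begin{proof}
The hypothesis on $f_n$ is the recurrence
$$(n+1)(n+c)f_{n+1}-B(n)f_n+9(n-1+a)(n-1+b)f_{n-1}=0.$$
Multiply by $g_n$. Use $(n+c)g_n=(n+b)g_{n+1}$ in the first term and
$(n-1+b)g_n=(n-1+c)g_{n-1}$ in the last.
\end{proof}

With suitable signs, the exchange acts on the four exponent differences by
\begin{equation}\label{eq: okamoto}
\theta_i\longmapsto\theta_i-\tfrac12(\theta_1+\theta_2+\theta_3+\theta_4).
\end{equation}
This is Okamoto's transformation. For Heun equations it is the Euler integral
transformation of Kazakov and Slavyanov \cite{KS}, a case of middle
convolution. It has been applied to Heun and Lam\'e equations of geometric
origin before, by Movasati and Reiter \cite{MovRei,Reiter}. The feature we will
exploit is that \eqref{eq: okamoto} is linear. If all four $\theta_i$ may be
scaled towards zero, then so may their transforms, and these can be made
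reciprocals of integers infinitely often.

\section{The cocompact groups}\label{sn: cocompact}

Let $u,v$ satisfy \eqref{eq: angles}. Adding the first and last equations
shows $u+v\le1/4$. In particular $\sum 1/m_i=6(u+v)<2$, so the orbifold is
hyperbolic. Set
$$a=1-3u-3v,\qquad b=1-3u-v,\qquad c=1-2u.$$

We start from the well-known cubic Belyi map (cf. the tables of \cite{VF})
$$J(z)=\frac{27z(1-z)^2}{(1+3z)^3},\qquad
1-J(z)=\frac{(1-9z)^2}{(1+3z)^3}.$$
The equation of ${}_2F_1(\frac a3,\frac{a+1}3;c;\,\cdot\,)$ has exponent
differences $2u,2v,1/3$ at $0,1,\infty$. The last singularity disappears on
pulling back, because $J$ has a triple pole. As is checked in appendix
\ref{apx: exponents}, the function
\begin{equation}\label{eq: f}
f(z)=(1+3z)^{-a}\,{}_2F_1\bigl(\tfrac a3,\tfrac{a+1}3;c;J(z)\bigr)
=\sum_{n\ge0}f_nz^n
\end{equation}
solves $H(a,b,c)$ with
\begin{equation}\label{eq: B}
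B(\vt)=10\vt^2+(10-24u-36v)\vt+3(1-3u-3v)(1-u-3v).
\end{equation}
Exchanging $b$ and $c$ gives the operator we want:
\begin{equation}\label{eq: main op}
L=\vt(\vt-3u-v)-zB(\vt)+9z^2(\vt+1-3u-3v)(\vt+1-2u).
\end{equation}
The exponent differences of both operators are shown in table
\ref{tab: exponents}. Those of $L$ are the numbers $1/m_i$.

\begin{table}[h]
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & $0$ & $1/9$ & $1$ & $\infty$ \\ \hline
$H(a,b,c)$ & $2u$ & $4v$ & $4u$ & $2v$ \\ \hline
$L=H(a,c,b)$ & $3u+v$ & $3v-u$ & $3u-v$ & $u+3v$ \\ \hline
\end{tabular}
\vspace{0.2cm}
\caption{Exponent differences before and after the transformation.}
\label{tab: exponents}
\end{center}
\end{table}

By Lemma \ref{lem: swap} the series
$$y(z)=\sum_{n\ge0}\frac{(c)_n}{(b)_n}f_nz^n$$
solves $L$, where $(c)_n=c(c+1)\cdots(c+n-1)$. We will check that it is a
period. Let $\oint$ denote integration over Pochhammer's double loop about $0$
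and $1$. If none of $p,q,q-p$ is an integer, the beta integral gives
$$\oint t^{p+n-1}(1-t)^{q-p-1}\,dt=C\,\frac{(p)_n}{(q)_n}\qquad(n\ge0)$$
with $C\ne0$ independent of $n$. This applies to $(p,q)=(\frac{a+1}3,c)$, which
gives Euler's integral for the hypergeometric function in \eqref{eq: f}. It
also applies to $(p,q)=(c,b)$, which passes from $f$ to $y$. Hence, for small
$z$, the function $y(z)$ is a nonzero constant multiple of
$\oint\!\oint\Phi\,dw\,dt$, where
\begin{gather*}
\Phi=t^{-2u}\,(1-t)^{-1-u-v}\,w^{-1/3-u-v}\,(1-w)^{-2/3-u+v}\,G^{\,u+v-1/3},\\
G=(1+3tz)^3-27\,tz\,(1-tz)^2\,w.
\end{gather*}

All the exponents are rational, so some power $\Phi^N$ is a rational function
of $z,t,w$. Adjoining its $N$th root defines a finite \'etale cover $S$ of the
open set $t(1-t)w(1-w)G\ne0$ in $\IC^3$. This is smooth over the $z$-line, and
$\Phi\,dw\wedge dt$ is a regular relative form on it. For small $z$ the
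function $G$ is close to $1$ on the product of the two double loops. So $\Phi$
is single-valued there, and this product lifts to a $2$-cycle in $S_z$.

Thus $y$ is a period. By Proposition \ref{prop: criterion}, $L$ is the
uniformising equation of $\Ga(u,v)$, and $\Ga(u,v)$ has a modular embedding.
This proves the first part of Theorem \ref{thm: main}.

Next we will find the group. The four cone points are real, so complex
conjugation is an isometry of the orbifold. Therefore the upper half of the
$z$-plane is a geodesic quadrilateral with angles $\pi/m_i$, and $\Ga(u,v)$
consists of the even words in the reflections in its sides. Given the angles,
such a quadrilateral has just one modulus.

\begin{prop}\label{prop: shape}
The geodesics containing the opposite sides $(-\infty,0)$ and $(1/9,1)$ are at
distance $\ell$, where
$$\cosh\ell=\cos2\pi u+\cos2\pi v.$$
Equivalently, the element of $\Ga(u,v)$ given by a circle $|z|=r$, with
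$1/9<r<1$, has trace $\pm T$, where $T=2\cos2\pi u+2\cos2\pi v$.
\end{prop}

\begin{proof}
The circle represents the product of the reflections in the two sides, so the
two statements are equivalent.

First consider $H(a,b,c)$. The map $J$ takes $[0,1/9]$ homeomorphically onto
$[0,1]$, with local degrees $1$ and $2$ at the ends. So the projective
monodromy around the circle is conjugate to $M_1^2M_0$, where $M_0,M_1$ are the
standard hypergeometric monodromy matrices. Scaled to have determinant one,
they satisfy
$$\tr M_0=2\cos2\pi u,\qquad\tr M_1=2\cos2\pi v,\qquad\tr(M_1M_0)=-1.$$
Hence $\tr(M_1^2M_0)=\tr(M_1)\tr(M_1M_0)-\tr M_0=-T$.

Since $u+v\le1/4$ we have $T>2$. The unscaled monodromy has determinant of
modulus one, so its eigenvalues $e^{2\pi i\nu}$ are distinct and have $\nu$
non-real. Each eigenvalue gives a solution $\sum_{n\in\nu+\IZ}f_nz^n$,
convergent for $1/9<|z|<1$. As $\nu$ is not real, the numbers $g_n$ of Lemma
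\ref{lem: swap} may all be taken nonzero, and $g_{n+1}/g_n\to1$ as
$|n|\to\infty$. Thus $\sum g_nf_nz^n$ converges in the same annulus and solves
$L$. So the two operators have the same monodromy eigenvalues around the
circle.
\end{proof}

(The last step is a simple case of the invariance of the traces $\tr(M_iM_j)$
under Okamoto transformations \cite{IIS}, which is used in the same way in
\cite{Boalch}.)

Now we can show that $\Ga_k$ is not arithmetic. Recall that if $\Ga$ is
arithmetic and $\si$ is nontrivial on $K$, then $\si(\tr(\ga)^2)\in[0,4]$ for
all $\ga\in\Ga$ (\cite{MR}, chapter 8). Put $N=35k$. For $\Ga_k$ the Galois
conjugates of $T=T_1$ are
$$T_j=2\cos(4\pi j/N)+2\cos(2\pi j/N),\qquad\gcd(j,N)=1.$$
If $1<j<N/12$ then $2<T_j<T_1$. In that case $T_j^2$ is a conjugate of
$T^2\in K$ which differs from $T^2$ and exceeds $4$. So it is enough to check
that the least prime $j$ not dividing $N$ satisfies $12j<N$. This is clear if
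$j=2$, and if $j=3$ then $N\ge70$. Otherwise $j\ge11$, and Bertrand's postulate
gives a prime $q\ge7$ with $j/2<q<j$. Then $30q$ divides $N$, so $N>15j$.

Finally, by Margulis' theorem the commensurator of a non-arithmetic lattice is
discrete (\cite{MR}, chapter 10). In appendix \ref{apx: maximal} we will show
that $\Ga(u,v)$ is a maximal Fuchsian group whenever $u\ne v$ and all
$m_i\ge79$. So for $k\ge16$ the group $\Ga_k$ is its own commensurator, and it
contains a conjugate of every group commensurable with it. The signatures are
distinct, so these $\Ga_k$ are pairwise incommensurable. Moreover $\Ga_k$
contains no triangle group, since it preserves a nonzero holomorphic quadratic
differential on $\IH$ and a cocompact triangle group does not. This completes
the proof of Theorem \ref{thm: main}.

\begin{rmk}
The ratio $u/v=2$ was chosen only because it gives small numbers. Every
rational ratio between $1$ and $3$ gives an infinite sequence of solutions of
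\eqref{eq: angles}, and some are listed in table \ref{tab: examples}. There are
only finitely many conjugacy classes of arithmetic Fuchsian groups of bounded
coarea \cite{Borel}. So, by appendix \ref{apx: maximal}, all but finitely many
groups in each sequence are non-arithmetic, maximal and incommensurable with
triangle groups.
\end{rmk}

\begin{table}[h]
\begin{center}
\begin{tabular}{|c|c|}
\hline
$(u,v)$ & $(m_1,m_2,m_3,m_4)$ \\ \hline
$(2,1)/(35k)$ & $(5k,\,35k,\,7k,\,7k)$ \\ \hline
$(7,3)/(144k)$ & $(6k,\,72k,\,8k,\,9k)$ \\ \hline
$(5,3)/(252k)$ & $(14k,\,63k,\,21k,\,18k)$ \\ \hline
$(4,3)/(585k)$ & $(39k,\,117k,\,65k,\,45k)$ \\ \hline
$(3,2)/(693k)$ & $(63k,\,231k,\,99k,\,77k)$ \\ \hline
\end{tabular}
\vspace{0.2cm}
\caption{Some sequences of cocompact groups with modular embeddings.}
\label{tab: examples}
\end{center}
\end{table}

\begin{rmk}
Continuous families of hyperbolic cone structures defined by periods were
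studied by Ghazouani and Pirio \cite{GP}, on the modular curves $Y_1(N)$. Their
structures always keep a cusp. On the edge $u=3v$ of our parameter region one
angle vanishes and the others are in the ratio $5:4:3$, as in their family on
$Y_1(6)$. It is the second parameter that allows us to close the last cusp.
\end{rmk}

\section{A non-abelian trace field}\label{sn: cubic}

The transformation \eqref{eq: okamoto} takes $(\frac14,\frac14,\frac14,-\frac14)$
to $(0,0,0,-\frac12)$. This suggests starting from an arithmetic group of
signature $(4,4,4,4)$ rather than from a triangle group. Such groups are
commensurable with those of signature $(1;2)$ listed by Takeuchi
\cite{Takeuchi}, and their trace fields need not be abelian. This is the
motivation for the example below, but the proof of Theorem \ref{thm: cubic}
will be direct.

The polynomial $x^3-4x-2$ is irreducible and has discriminant $148$, which is
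not a square. Its roots are
$$\la=2.214\ldots,\qquad -0.539\ldots,\qquad -1.675\ldots\,.$$
Let $Q\subset\IH$ be the quadrilateral with vertices $i,\infty,\la/2,1$. Its
angles are $\pi/2,0,0,0$. Number its sides in this order, so that side $1$
joins $i$ to $\infty$. The reflections in the sides are
$\tau\mapsto R_j\bar\tau$, where
\begin{gather*}
R_1=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\qquad
R_2=\begin{pmatrix}-1&\la\\0&1\end{pmatrix},\\
R_3=\frac1{\la-2}\begin{pmatrix}\la+2&-2\la\\4&-\la-2\end{pmatrix},\qquad
R_4=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{gather*}
They generate a discrete group $W$ with fundamental domain $Q$. Its even
subgroup $\Ga$ is a lattice of signature $(2,\infty,\infty,\infty)$.

Each $R_j$ has determinant $-1$, and $2/(\la-2)=\la^2+2\la$, so
$\Ga\subset\PSL_2(\IZ[\la])$. Also $\tr(R_2R_4)=\la$, so
$K=\IQ(\la^2)=\IQ(\la)$. An arithmetic group with cusps has $K=\IQ$, so $\Ga$
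is not arithmetic.

It remains to construct $\phi_\si$ when $\si(\la)=\mu$ is one of the two other
roots. All we will use is that $-2<\mu<0$. The matrices $R_j^\si$ give the
reflections in the following four circles:
$$C_1:\ \re\tau=0,\qquad C_2:\ \re\tau=\mu/2,\qquad C_4:\ |\tau|=1,$$
and $C_3$, the circle with diameter $[\mu/2,1]$. Travel in the upper half-plane
from $i$ to $\infty$ along $C_1$, then to $\mu/2$ along $C_2$, then to $1$
along $C_3$, and back to $i$ along $C_4$. This is a Jordan curve. It bounds a
domain $\Omega\subset\IH$ with three ideal vertices and an angle $3\pi/2$ at
$i$.

For a triangle one would now just apply the Riemann mapping theorem, as in
\cite{CW}. For a quadrilateral the conformal moduli must first be made to
agree, and the reflex angle gives us room to do this. Two arcs starting at $i$
cut across $\Omega$: the arc $A_+$ of $C_1$ going down to $C_3$, and the arc
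$A_-$ of $C_4$ going left to $C_2$. For $0<s<1$ let $\Omega_{\pm s}$ be $\Omega$
slit along the initial fraction $s$ of $A_\pm$, and put $\Omega_0=\Omega$.

We regard each $\Omega_s$ as a quadrilateral, counting both banks of the slit
as part of side $1$ if $s>0$, and as part of side $4$ if $s<0$. (So for
$s\ne0$ the vertex at $i$ is the corner of angle $\pi/2$.) In all cases side
$j$ lies in $C_j$.

Let $M(s)$ be the extremal distance between sides $1$ and $3$ in $\Omega_s$.
The domains vary continuously in the sense of kernel convergence and their
boundaries are uniformly locally connected, for $s$ in a compact subinterval of
$(-1,1)$. So the normalised Riemann maps vary continuously, uniformly on the
closed disc (\cite{Pom}, section 2.2), and $M$ is continuous. As $s\to1$ the
tip of the slit comes within a distance $\varepsilon\to0$ of the end of $A_+$.
Circular arcs centred at that end join side $1$ to side $3$, and they give
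$M(s)=O(1/\log(1/\varepsilon))$. Similarly, as $s\to-1$ the extremal distance
$1/M(s)$ between sides $2$ and $4$ tends to zero. Hence $M$ takes every
positive value.

Choose $s$ so that $\Omega_s$ and $Q$ have the same modulus. Their sides are
numbered in opposite senses. So there is a conformal map $\phi$ from the
interior of $Q$ onto the complex conjugate of $\Omega_s$, continuous up to the
boundary and taking side $j$ into $C_j$. Extend it to $\IH$ by
$$\phi(g\tau)=g^\si\phi(\tau)\qquad(g\in W,\ \tau\in Q).$$
This is well defined, because the stabiliser in $W$ of a point of $Q$ is
generated by the reflections in the sides through it. The extension is
continuous, and holomorphic away from the mirrors, so it is holomorphic. It
maps $\IH$ equivariantly to the lower half-plane, and this proves Theorem
\ref{thm: cubic}.

\begin{rmk}
The slit argument is a concrete case of a phenomenon found by Deroin and
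Tholozan \cite{DT}: their supra-maximal representations admit equivariant
holomorphic maps for every complex structure on the punctured sphere.
\end{rmk}

We end by noting what has not been done. All the groups above have coarea less
than $4\pi$, and the degree of the trace field of $\Ga_k$ tends to infinity. We
do not know whether there are infinitely many non-arithmetic cocompact classes
with a modular embedding and a fixed trace field. Nor do we know a cocompact
analogue of Theorem \ref{thm: cubic}.

\appendix
\section{}\label{apx: exponents}

This appendix contains the computations of exponents used above. Write
\eqref{eq: heun} as $P_2\vt^2+P_1\vt+P_0$, so that
$$P_2=(1-z)(1-9z),\qquad P_1=c-1-B_1z+9(a+b)z^2.$$
At a root $z_0$ of $P_2$ the exponents are $0$ and
$1-P_1(z_0)/(z_0P_2'(z_0))$. So the exponents of $H(a,b,c)$ are $0,1-c$ at
$z=0$, and $a,b$ at $z=\infty$, and $0,\theta_2$ at $z=1/9$, and $0,\theta_3$
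at $z=1$, where
$$\theta_2=1+\frac{a+b+9c-9-B_1}{8},\qquad
\theta_3=1-\frac{9a+9b+c-1-B_1}{8}.$$
Put $\theta_1=c-1$ and $\theta_4=a-b$. Then $\sum\theta_i=2(c-b)$, and
exchanging $b$ and $c$ subtracts $c-b$ from each $\theta_i$. This is
\eqref{eq: okamoto}.

Now consider \eqref{eq: f}. The hypergeometric equation has exponents $0,2u$
at $0$, and $0,2v$ at $1$, and $\frac a3,\frac{a+1}3$ at $\infty$. The map $J$
is ramified only at $1$, $1/9$ and $-1/3$, with indices $2,2,3$. Pull back and
multiply the solutions by $(1+3z)^{-a}$. At $z=-1/3$ there are then holomorphic
solutions vanishing to orders $0$ and $1$, so this point is not singular. The
exponents at $0,1/9,1,\infty$ are
$$(0,2u),\qquad(0,4v),\qquad(0,4u),\qquad(a,a+2v)=(a,b).$$
The resulting equation is therefore $H(a,b,c)$ for some $B$. The condition
$\theta_2=4v$ gives $B_1=10-24u-36v$. The recurrence at $n=0$ gives
$$B_0=cf'(0)=c\Bigl(-3a+\frac{3a(a+1)}{c}\Bigr)=3a(a+1-c).$$
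This is \eqref{eq: B}. Finally $\theta=(-2u,4v,4u,-2v)$ and $c-b=u+v$, which
gives table \ref{tab: exponents}.

\section{}\label{apx: maximal}

\begin{prop}
If $u\ne v$ and all $m_i\ge79$, then $\Ga(u,v)$ is not properly contained in
any Fuchsian group.
\end{prop}

\begin{proof}
Suppose $\Ga=\Ga(u,v)$ has index $d\ge2$ in a Fuchsian group $\Ga'$. The
orbifold $\IH/\Ga'$ has genus zero and a cone point of order at least $79$. So
its area is at least $2\pi(\frac16-\frac1{79})$, the value for the signature
$(2,3,79)$. The area of $\IH/\Ga$ is less than $4\pi$, so $d\le12$.

Call a cone point of $\IH/\Ga'$ \emph{marked} if it is the image of a cone
point of $\IH/\Ga$, and let $j$ be the number of marked points. A marked point
has order greater than $d$, so every point above it is a cone point of
$\IH/\Ga$. Within its fibre the angles $1/m_i$ are proportional to the
ramification indices. Above an unmarked cone point of order $l$, all
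ramification indices equal $l$. The Riemann--Hurwitz formula therefore reads
$$d\Bigl(j-2+\sum_{\text{unmarked}}\bigl(1-\tfrac1l\bigr)\Bigr)=2,$$
and so $j\le3$.

If $j=3$ then $d=2$. The covering involution then fixes two of the points
$0,1/9,1,\infty$ and exchanges the other two. This is impossible, since their
cross-ratio is not harmonic.

In the remaining cases only the angles matter, so by symmetry we may assume
$r=u/v>1$. Then $1<r<3$, and the angles are proportional to
$$3r+1,\qquad3-r,\qquad3r-1,\qquad r+3.$$

If $j=2$ then $d\le4$. Suppose first that each marked fibre has two points.
Then the angles form two pairs, each with ratio $1$, $2$ or $3$. The ratios of
$3r+1$ to $3r-1$ and to $r+3$ lie strictly between $1$ and $2$, and its ratio
to $3-r$ exceeds $2$. So $3r+1=3(3-r)$, that is $r=4/3$. But then the other
pair has ratio $13/9$. Suppose instead that one fibre has three points. Then
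three of the angles are proportional to $1,1,1$ or to $1,1,2$. However two
angles are equal only if $r=2$, when the four are proportional to $7,1,5,5$.

If $j=1$, the four ramification indices are
$$e_1=3U+V,\quad e_2=3V-U,\quad e_3=3U-V,\quad e_4=U+3V$$
for some real numbers with $0<V<U<3V$ and $6(U+V)=d\le12$. The numbers
$2V=e_1-e_3$, $2U=e_4-e_2$ and $U+V=e_1-2U$ are integers. The first two of
these facts, together with the inequalities, force $(U,V)=(1,1/2)$. This
contradicts the third.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFMS}
U.~Bader, D.~Fisher, N.~Miller, and M.~Stover, \emph{Arithmeticity,
superrigidity and totally geodesic submanifolds of complex hyperbolic
manifolds}, Invent. Math. \textbf{233} (2023).

\bibitem{BU}
G.~Baldi and E.~Ullmo, \emph{Special subvarieties of non-arithmetic ball
quotients and Hodge theory}, Ann. of Math. \textbf{197} (2023).

\bibitem{Boalch}
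P.~P. Boalch, \emph{Some explicit solutions to the Riemann--Hilbert problem},
arXiv:math/0501464.

\bibitem{Borel}
A.~Borel, \emph{Commensurability classes and volumes of hyperbolic
$3$-manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{8} (1981),
1--33.

\bibitem{BM}
I.~I. Bouw and M.~M\"oller, \emph{Differential equations associated with
nonarithmetic Fuchsian groups}, J. London Math. Soc. \textbf{81} (2010),
65--90.

\bibitem{Calta}
K.~Calta, \emph{Veech surfaces and complete periodicity in genus two},
J. Amer. Math. Soc. \textbf{17} (2004), 871--908.

\bibitem{CC}
D.~V. Chudnovsky and G.~V. Chudnovsky, \emph{Computer algebra in the service of
mathematical physics and number theory}, Computers in Mathematics (Stanford,
1986), Dekker, New York, 1990.

\bibitem{CW}
P.~Cohen and J.~Wolfart, \emph{Modular embeddings for some non-arithmetic
Fuchsian groups}, Acta Arith. \textbf{56} (1990), 93--110.

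\bibitem{Del71}
P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40}
(1971), 5--57.

\bibitem{Del87}
P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, Discrete
Groups in Geometry and Analysis, Progr. Math., vol.~67, Birkh\"auser, 1987,
pp.~1--19.

\bibitem{DT}
B.~Deroin and N.~Tholozan, \emph{Supra-maximal representations from fundamental
groups of punctured spheres to $\PSL(2,\IR)$}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{52} (2019).

\bibitem{GP}
S.~Ghazouani and L.~Pirio, \emph{Moduli spaces of flat tori and elliptic
hypergeometric functions}, M\'em. Soc. Math. Fr. \textbf{164} (2020).

\bibitem{IIS}
M.~Inaba, K.~Iwasaki, and M.-H. Saito, \emph{B\"acklund transformations of the
sixth Painlev\'e equation in terms of Riemann--Hilbert correspondence},
Int. Math. Res. Not. (2004), no.~1, 1--30.

\bibitem{KS}
A.~Ya. Kazakov and S.~Yu. Slavyanov, \emph{Integral relations for Heun-class
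special functions}, Theoret. and Math. Phys. \textbf{107} (1996).

\bibitem{MR}
C.~Maclachlan and A.~W. Reid, \emph{The arithmetic of hyperbolic
$3$-manifolds}, Graduate Texts in Math., vol.~219, Springer, 2003.

\bibitem{McM03}
C.~T. McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular
surfaces}, J. Amer. Math. Soc. \textbf{16} (2003), 857--885.

\bibitem{McM23}
C.~T. McMullen, \emph{Billiards and Teichm\"uller curves}, Bull. Amer. Math.
Soc. \textbf{60} (2023), 195--250.

\bibitem{Moller}
M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve},
J. Amer. Math. Soc. \textbf{19} (2006), 327--344.

\bibitem{MovRei}
H.~Movasati and S.~Reiter, \emph{Heun equations coming from geometry},
Bull. Braz. Math. Soc. \textbf{43} (2012).

\bibitem{Pom}
Ch.~Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{Reiter}
S.~Reiter, \emph{Halphen's transform and middle convolution}, preprint, 2009.

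\bibitem{SW}
P.~Schmutz Schaller and J.~Wolfart, \emph{Semi-arithmetic Fuchsian groups and
modular embeddings}, J. London Math. Soc. \textbf{61} (2000), 13--24.

\bibitem{Simpson}
C.~T. Simpson, \emph{Constructing variations of Hodge structure using
Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc.
\textbf{1} (1988), 867--918.

\bibitem{Stover}
M.~Stover, \emph{Cocompact Fuchsian groups with a modular embedding}, preprint,
2025.

\bibitem{Takeuchi}
K.~Takeuchi, \emph{Arithmetic Fuchsian groups with signature $(1;e)$},
J. Math. Soc. Japan \textbf{35} (1983), 381--407.

\bibitem{VF}
R.~Vid\=unas and G.~Filipuk, \emph{Parametric transformations between the Heun
and Gauss hypergeometric functions}, Funkcial. Ekvac. \textbf{56} (2013).

\end{thebibliography}
\end{document}
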